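# Proof of topological order-by-disorder for dipolar bosons in a zig-zag lattice, and stability of the Haldane gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak orbital fluctuations have been predicted to turn the paramagnet of two-component dipolar bosons in a zig-zag lattice into a Haldane state. We prove this for the full spin-orbital model, uniformly in the system size, in two open regions of the phase diagram. The state is selected by a bilinear-biquadratic chain, which passes through the AKLT point along an explicit line. The main tool is a general theorem: a gapped chain with a unique translation-invariant ground state stays gapped under every weak short-range perturbation. In particular, the gap of the spin-1 Heisenberg chain is stable. We also prove that this chain has nonzero string order.

Mott insulators in optical lattices [1] give access to quantum magnets with tunable couplings, and the Haldane phase has been observed in such a system [2]. Sun and Vekua [3] proposed an unusual route to this phase. Dipolar bosons in the $p$ bands of a zig-zag lattice form decoupled spins 1, and arbitrarily weak orbital mixing should bind these into a Haldane chain [4]. Their evidence was a perturbative Heisenberg coupling and simulations of 96 sites.

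The spin-1 Heisenberg chain is now much better understood. OpenAI gave a computer-assisted proof of its gap on even rings [5]. Tasaki proved that its translation-invariant ground state is unique [6] and has a nontrivial topological index [7]. The gap proof extends to some other reflection-positive models [6,8].

These results do not establish the prediction of Ref. [3]. Higher orders in the mixing produce multi-spin terms that need not be reflection positive. Moreover, at fixed mixing the perturbation of a long chain is far larger in norm than the orbital gap. We overcome both difficulties below.

The model [3], on a ring of $L=2n$ sites, is $H=H_0-\lambda\sum_i\sigma_i^x$ with

$$
\begin{aligned}
H_0={}&-\sum_i\big(2\mathbf S_i\!\cdot\!\mathbf S_{i+1}+\tfrac32-\alpha\big)[1+(-1)^i\sigma^z_i][1+(-1)^i\sigma^z_{i+1}]\\
&+2\Delta\sum_i\mathbf S_i\!\cdot\!\mathbf S_{i+1}[1-\sigma_i^z\sigma^z_{i+1}]+2aL .
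\end{aligned}\tag{1}
$$

Here $\mathbf S_i$ is a spin ½, the Pauli matrices act on the orbital, $\Delta>0$, and $a=2-\alpha$. We have added the last term for convenience. Throughout, $C$ and $c$ are positive constants independent of the length, which may change from line to line.

***Ground states without orbital mixing*** – Write $\to$ or $\leftarrow$ for $(-1)^i\sigma_i^z=+1$ or $-1$. In these variables $H$ commutes with the one-site translation $\Theta$. Call a bond $\to\leftarrow$ a *cell*, and a bond with parallel arrows a *wall*. Bonds $\to\leftarrow$ and $\leftarrow\to$ are equal in number, so

$$
\tfrac14H_0=\sum_{\rm walls}\big(\tfrac a2+\Delta\,\mathbf S_i\!\cdot\!\mathbf S_{i+1}\big)+2\sum_{\rm cells}\Pi_{i,i+1},\tag{2}
$$

where $\Pi$ projects on the singlet. Let $d_i$ be the projector on bond $(i,i+1)$ being a *defect*, meaning a wall or a singlet cell. Put $N_0=\sum_id_i$. The paramagnetic region found in Ref. [3] is

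$$
a>a_c=\tfrac\Delta2-1+\sqrt{1+\Delta+\Delta^2}.\tag{3}
$$

**Lemma 1.** In the region (3), $H_0\ge c_0N_0$ for some $c_0>0$.

*Proof.* Since $a_c\ge\Delta$, two consecutive walls contribute at least $a-\Delta\ge a-a_c$ to (2). Cut the ring at the bonds $\leftarrow\to$, and remove walls in pairs from both ends of each piece. What remains is a cell with at most one wall on each side. (A ring consisting only of walls is covered by pairs.)

With two walls left, the spin terms have eigenvalues $\pm\Delta/2$, $1\pm\sqrt{1+\Delta^2/4}$ and $1-\Delta/2\pm\sqrt{1+\Delta+\Delta^2}$. The lowest is $-a_c$. With one wall left, the lowest is $1-\Delta/4-\frac12\sqrt{4+2\Delta+\Delta^2}\ge-a_c/2$.

Hence $H_0/4\ge\frac12(a-a_c)N_{\rm wall}$. Also $H_0/4\ge2N_{\rm singlet}-\frac34\Delta N_{\rm wall}$. A convex combination of the two bounds gives the claim. ∎

The ground space therefore consists of two spin-1 chains. One has spins $\mathbf T_j=\mathbf S_{2j}+\mathbf S_{2j+1}$ and $\sigma^z=+1$, and the other is its image under $\Theta$. We write $\psi^\pm$ for the two copies of a spin-1 state $\psi$.

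***Orbital fluctuations*** – Take adjacent cells $(1,2)$ and $(3,4)$. Flipping orbital 2 gives an intermediate Hamiltonian $4h$, where

$$
h=\nu-\Delta\Pi_{12}+2\Pi_{34}-\Delta\Pi_{23},\qquad \nu=a+\Delta/2 .
$$

Flipping orbital 3 gives the mirror image. At total spin $s$ of the two cells, the second-order energy is thus $-\lambda^2G_s/2$, where $G_s$ is the expectation of $h^{-1}$ in the two-triplet state.

For $s=0,1$ the projector $\Pi_{23}$ has rank one. For $s=1$ its weights on the triplet-triplet, singlet-triplet and triplet-singlet states are $\frac12,\frac14,\frac14$. For $s=0$ its weights on the triplet-triplet and singlet-singlet states are $\frac34,\frac14$. The rank-one inversion formula gives

$$
G_2=\frac1\nu,\qquad G_1=\frac1\nu+\frac{\Delta}{2\nu^2D_1},\qquad G_0=\frac1\nu+\frac{3\Delta}{4\nu^2D_0},
$$

$$
D_1=1-\frac\Delta4\Big[\frac2\nu+\frac1{\nu-\Delta}+\frac1{\nu+2}\Big],\qquad
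D_0=1-\frac\Delta4\Big[\frac3\nu+\frac1{\nu+2-\Delta}\Big].
$$

Up to a constant, the second-order Hamiltonian is $\lambda^2JK_\beta$, with

$$
K_\beta=\sum_j\big[\mathbf T_j\!\cdot\!\mathbf T_{j+1}+\beta(\mathbf T_j\!\cdot\!\mathbf T_{j+1})^2\big],\qquad
J=\frac{\Delta}{8\nu^2D_1},\qquad \beta=1-\frac{D_1}{D_0}.\tag{4}
$$

Lemma 1 gives $h>0$, and $\nu>\Delta$, so $D_0,D_1>0$. Furthermore

$$
D_0-D_1=\frac{\Delta^2}4\Big[\frac1{\nu(\nu-\Delta)}-\frac1{(\nu+2)(\nu+2-\Delta)}\Big]>0 .
$$

Thus $J>0$ and $0<\beta<1$ in the whole region (3). The pure Heisenberg chain of Ref. [3] is reached only as $\Delta/a\to0$, where $\beta=O(\Delta^2/a^2)$. At the point simulated there, $\alpha=1$ and $\Delta=0.1$, Eq. (4) gives $\beta\approx0.002$. This explains the agreement they observed.

The Affleck-Kennedy-Lieb-Tasaki (AKLT) value $\beta=1/3$ [9] is attained on the line

$$
\frac3y+\frac3{y+2+\Delta}-\frac2{y+2}=\frac4\Delta,\qquad y=2-\alpha-\frac\Delta2 .\tag{5}
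$$

The left side decreases with $y>0$. For $0<\Delta\le1$ it crosses $4/\Delta$ between $y=3\Delta/4$ and $y=\Delta$. The solution has $\alpha>0$, and it lies inside (3) because $\sqrt{1+\Delta+\Delta^2}-1\le3\Delta/4$.

To state the results we need three terms.

- An *interaction of class $\theta\in(0,1]$ and strength $M$* is a sum of Hermitian terms $\Phi_x$ with $\|\Phi_x\|\le M$ and tails $Me^{-r^\theta}$. That is, for every $r$, $\Phi_x$ is within $Me^{-r^\theta}$ of an operator supported within distance $r$ of $x$.
- A *flow* is a unitary generated in unit time by a time-dependent interaction whose class and strength are independent of the length.
- The *string operator* [10] is $O_{jk}=-T_j^z\exp(i\pi\sum_{j<l<k}T_l^z)\,T_k^z$.

Let $\psi_\beta$ and $\gamma_n(\beta)$ be the ground state and gap of $K_\beta$ on $n$ sites.

**Theorem 1.** There is $\delta>0$ with the following property. Let $(\alpha,\Delta)$ satisfy (3), with $\beta<\delta$ or $|\beta-\frac13|<\delta$. Then there are $\lambda_0>0$ and $L_0$ such that (a)–(c) hold for all $0<|\lambda|<\lambda_0$ and all even $L\ge L_0$, with errors uniform in $L$.

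(a) The splitting $E_1-E_0$ of the two lowest levels of $H$ vanishes at least as a stretched exponential in $L$. The next level satisfies

$$
E_2-E_0=\lambda^2J\gamma_n(\beta)\big[1+O(|\lambda|^{1/2})\big],\qquad \gamma_n(\beta)\ge c .
$$

(b) The two lowest levels are spanned by $\Psi^\pm=\mathcal U\psi_\beta^\pm$, where $\mathcal U$ is a flow with SU(2)-invariant terms. These states have $\langle\sigma_i^z\rangle=\pm1+O(\lambda)$.

(c) For strings of any length,

$$
|\langle\Psi^+|O_{jk}|\Psi^+\rangle-\langle\psi_\beta|O_{jk}|\psi_\beta\rangle|\le C|\lambda| .
$$

Moreover, $\liminf_{k-j\to\infty}\liminf_{L\to\infty}\langle\Psi^+|O_{jk}|\Psi^+\rangle>0$. On the line (5) this string order is $\frac49+O(\lambda)$.

The theorem covers a wedge $0<\Delta<c(2-\alpha)$ and a neighbourhood of the line (5). Part (b) places the ground states in the symmetry-protected phase of the Heisenberg or AKLT chain, respectively. The proof rests on the following general result.

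**Theorem 2.** Let $K=\sum_xk_x$ be a translation-invariant nearest-neighbour chain with finite-dimensional sites. Assume:

- (H1) On infinitely many rings, $K$ has a unique ground state and a gap of at least $\gamma>0$.
- (H2) Exactly one translation-invariant state $\omega$ of the infinite chain minimizes $\omega(k_0)$.

Then for every $\theta$ there is $\eta>0$ such that, for every interaction $V$ of class $\theta$ and strength at most $\eta$, the Hamiltonian $K+V$ has a unique ground state and a gap at least $c$ on all sufficiently long rings. No symmetry or translation invariance of $V$ is required.

Both hypotheses hold for $K_{1/3}$ [9]. For $K_0$, (H1) is the theorem of Ref. [5]. Hypothesis (H2) follows from Theorem 2.1 of Ref. [6], because translation-invariant energy minimizers are ground states [11]. The Haldane gap therefore survives all weak short-range perturbations, and it also holds on long odd rings. Only our statements near $\beta=0$ depend on the computer-assisted input.

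Order-by-disorder was introduced for conventional magnetic order [12]. Exact Haldane ground states of bosons are known in flat-band models [13]. Gap stability was proved for the AKLT chain by Yarotsky [14], whose reduction to a product state on large blocks we also use. It was proved in Refs. [15] for frustration-free models satisfying local gap and local topological order conditions. Kitaev and Hastings [16] rewrote gapped Hamiltonians as sums of terms that exactly or nearly annihilate the ground state. Our new step is to show that (H1) and (H2) force the energy to grow linearly with the number of excitations.

The rest of the paper proves the two theorems.

***Perturbing a rigid Hamiltonian*** – Consider commuting projectors $q_x$ on a ring of $n$ sites, each supported within a fixed distance $R$ of $x$. Put $P=\prod_x(1-q_x)$ and $P_{x,r}=\prod_{|y-x|\le r}(1-q_y)$. We call $N=\sum_xq_x$ a *counter* if $P\ne0$ and

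$$
\|BP_{x,r+R}\|=\|BP\|\tag{6}
$$

for all $B$ supported within distance $r\le n/4$ of $x$. An example is the number of sites deviating from a product state, conjugated by a finite-depth circuit.

We call $K$ *rigid* if on all long rings there are a flow $U$ and a counter with $P$ of rank one such that

$$
U^*(K-E)U\ge\kappa N,\qquad (K-E)UP=0,\tag{7}
$$

with $\kappa>0$ and $R$ independent of $n$. The next lemma follows the strategy of Refs. [15]. We need its threshold to be polynomial in $\kappa$ and independent of the local dimension.

**Lemma 2.** Let $A$ and $V$ have class $\theta$ and strengths $M$ and $\eta$. Suppose that $AP=0$ and $A\ge\kappa N$ for a counter $N$, with $0<\kappa\le1$. Assume one of the following:

1. $P$ has rank one.
2. The range of $P$ has an orthonormal basis $\Omega^\pm$ with $\langle\Omega^+|B|\Omega^-\rangle=0$ for all $B$ as in (6). Some unitary exchanges $\Omega^\pm$ up to phases and maps $A_x,V_x$ to $A_{x+1},V_{x+1}$.

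Put $\xi=\kappa^{-1/\theta}$, $p=3+5/\theta$ and $\rho=C(\eta\kappa^{-p})^{1/2}$, where $C$ depends only on $M,\theta,R$. If $\rho\le\frac14$, there is a unitary $U$ with $U^*(A+V)U=E+A+W$, where

$$
[W,P]=0,\qquad \pm W(1-P)\le\rho\kappa N,\qquad \|WP\|\le\rho\kappa\,e^{-c(n/\xi)^{\theta/2}}.\tag{8}
$$

In case 1, $WP=0$. For fixed $\kappa$, $U$ is a flow of class $\theta/3$.

*Proof.* Suppose that for $s\le s_0$ the lowest $\operatorname{rank}P$ levels of $A+sV$ are separated from the others by at least $\kappa/4$. Let $\tau^s_t$ be the corresponding dynamics. We use the spectral flow and filter of Refs. [17],

$$
D=\sum_x\int g(\kappa t)\tau_t^s(V_x)\,dt,\qquad \mathcal F_s(B)=\int\kappa f(\kappa t)\tau^s_t(B)\,dt .
$$

Here $f,g$ are fixed real functions bounded by $Ce^{-\sqrt{|t|}}$, and $\int f=1$. The unitary $U_s$ generated by $D$ transports $P$ to the low-energy projector, and every $\mathcal F_s(B)$ commutes with that projector. Hence the operators

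$$
W_x=U_s^*\mathcal F_s(A_x+sV_x)U_s-\mathcal F_0(A_x)
$$

commute with $P$ and sum to $U_s^*(A+sV)U_s-A$.

By the Lieb-Robinson bound [17], $\tau_t^s(A_x)$ and $\tau_t^s(V_x)/\eta$ have tails $Ce^{C|t|-cr^\theta}$. Split the integrals at $|t|=c'r^\theta$ with $c'$ small. The filtered terms then have tails

$$
T(r)=Ce^{-c(r/\xi)^{\theta/2}},
$$

and the terms of $D$ have tails $(\eta/\kappa)T(r)$. After grouping $\lceil\xi\rceil$ sites, $D$ has strength $O(\zeta)$, where $\zeta=\eta\xi/\kappa\le1$, and its decay is independent of $\kappa$. A second use of the Lieb-Robinson bound gives $W_x$ tails of the form $T(r)$.

We also have $\|[V,\tau_t^s(A_x)]\|\le C\eta(1+|t|)^{1/\theta}$. Duhamel's formula therefore bounds $\mathcal F_s(A_x)-\mathcal F_0(A_x)$ by $C\zeta$. The commutator of $D$ with a filtered term obeys the same bound. Thus $\|W_x\|\le C\zeta$.

In case 2, replace $W_x$ by $(W_x+W_{x+1})/2$, which has equal expectations in $\Omega^\pm$. In both cases, subtract the expectation and absorb it in $E$. Then $W_xP=0$ in case 1, and $\|W_xP\|\le\min\{C\zeta,T(n/4)\}$ in case 2. Summing over $x$ gives the last bound in (8).

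Truncating $W_x$ and using (6) now gives $\|W_xP_{x,r-1}\|\le t_r:=\min\{C\zeta,T(r)\}$, with adjusted constants and $P_{x,-1}=1$. The projectors $e_r=P_{x,r-1}-P_{x,r}$ sum to $1-P$. They satisfy $e_r\le q_{x-r}+q_{x+r}$ and $\|e_rW_xe_{r'}\|\le t_{\max(r,r')}$. By Cauchy-Schwarz and summation over $x$,

$$
\pm W(1-P)\le2N\sum_{r,r'}t_{\max(r,r')}\le C\sqrt\zeta\,\xi^2N .
$$

This proves (8) for $s\le s_0$. But (8) implies a separation of at least $\kappa/2$, so by continuity we may take $s_0=1$. ∎

We record two consequences.

First, rigidity survives weak perturbations: apply the lemma after conjugating by the flow in (7). All excitation energies change by a factor $1+O(\sqrt\eta)$.

Second, $D$ is built from $A$ and $V$ alone, so it can be rotated back and estimated in the original frame. Suppose the terms of the Hamiltonian are SU(2) invariant there. Truncate each term of $D$, by a partial trace, to a ball avoiding the ends of $O_{jk}$. The truncated term commutes with $O_{jk}$. Hence, for all $j,k$,

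$$
\|U^*O_{jk}U-O_{jk}\|\le C\zeta .\tag{9}
$$

The same bound holds for $\sigma_i^z$.

***Gapped chains are rigid*** – To prove Theorem 2 it remains to show that (H1) and (H2) imply rigidity. Let $k_x$ act on $(x,x+1)$ and normalize $\omega(k_x)=0$. We write $\epsilon_r$ for any bound of the form $Ce^{-cr}$.

The ring ground states in (H1) are translation invariant, and their limit points minimize the energy density. They therefore converge to $\omega$. For local $X$ this gives

$$
\omega([K,X])=0,\qquad \omega(X^*[K,X])\ge\gamma\big(\omega(X^*X)-|\omega(X)|^2\big).\tag{10}
$$

Such a state is pure and split [18]. This means that it is represented by a vector $\Omega\in\mathcal H_L\otimes\mathcal H_R$, where the sites $x\le0$ and $x\ge1$ act irreducibly on the two factors.

*Step 1: decoupling.* For an interval $I$ and any set $I'$ at distance at least $r$ from it, we claim

$$
\|\omega_{I\cup I'}-\omega_I\otimes\omega_{I'}\|\le\epsilon_r,\tag{11}
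$$

uniformly in $I$ and $I'$.

We use two known facts about the rings. Connected correlations between $I$ and $I'$ are at most $\epsilon_r$ times the operator norms, with a prefactor depending only on the boundary of $I$ [19]. The Rényi-½ entropy of $I$ is bounded [20], as one sees by folding the ring into an open chain.

By the second fact, the Schmidt weights beyond the largest $m$ sum to at most $C/m$. Compress a test operator to the leading $m$ Schmidt vectors and expand it in $m^2$ matrix units. This bounds the left side of (11) by $Cm^{-1/2}+m^2\epsilon_r$. Optimize $m$ and pass to the limit. By uniformity, (11) also holds for half-lines.

*Step 2: disentangling one cut.* Let $\Phi=\Omega_L\otimes\Omega_R$ be a leading Schmidt pair of $\Omega$. Let $P_L,P_R$ project on its factors. We construct a unitary $u$ with exponential tails around the cut such that $u\Omega=\Phi$. Related disentanglers appear in Refs. [21].

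Since $\Phi\propto P_L\Omega$, Eq. (11) shows that $\Phi$ and $\Omega$ agree within $\epsilon_r$ on $(r,\infty)$. The same holds on $(-\infty,-r)$, and by (11) on the union. Uhlmann's theorem gives unitaries $w_r$ on $[-r,r]$ with $\|w_r\Omega-\Phi\|\le\epsilon_r$. We must modify them so that they converge in norm.

By (11) and Uhlmann's theorem, there is an isometry $Y$ from the sites $r<|x|\le2r$ to two auxiliary factors such that $\|Y\Omega-\phi_{\rm in}\otimes\phi_{\rm out}\|\le\varepsilon$, with $\varepsilon=\epsilon_r$. Here $\phi_{\rm in}$ purifies $\omega_{[-r,r]}$. The operator $Y^*(1-|\phi_{\rm in}\rangle\langle\phi_{\rm in}|)Y$ acts on $[-2r,2r]$ and has expectation at most $\varepsilon^2$. Let $F$ be its spectral projector for $[0,\varepsilon]$. Then

$$
\omega(1-F)\le\varepsilon,\qquad \|XF\|\le\|X\Omega\|+\sqrt\varepsilon\,\|X\|\quad\text{for $X$ on }[-r,r].\tag{12}
$$

Suppose $u^{(r)}$ is a unitary on $[-r,r]$ with $\|u^{(r)}\Omega-\Phi\|\le\epsilon_r$. Put $z=u^{(r)*}w_r$. By (12), $\|(z-1)F\|\le\epsilon_r$. Let $z'$ be the unitary polar factor of $zF+z(1-F)z^*(1-F)$. It satisfies $z'F=zF$ and $\|z'-1\|\le\epsilon_r$. Set $u^{(2r)}=u^{(r)}z'$. Then

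$$
\|u^{(2r)}\Omega-w_r\Omega\|\le2\|(1-F)\Omega\| .
$$

This bound does not involve the previous error, so we can iterate, starting from $u^{(r_0)}=w_{r_0}$ with $r_0$ large. The sequence converges to the required $u$.

*Step 3: the boundary operator.* Put $K_<=\sum_{x<0}k_x$ and $K_>=\sum_{x>0}k_x$. Then $uKu^*=K_<+K_>+v$, where $v=k_0+\sum_x(uk_xu^*-k_x)$ has exponential tails.

Let $X_L,X_R$ act on opposite halves and have zero expectation in $\Phi$. Stationarity in (10) gives $\langle\Phi|[v,X_LX_R]|\Phi\rangle=0$, because the contributions of $K_<$ and $K_>$ factorize and vanish. By Kaplansky density this extends to all bounded operators on the two factors with zero expectation. Choosing them of rank one yields

$$
(1-P_L)(1-P_R)v\Phi=0 .
$$

Let $v_R=\langle\Omega_L|v|\Omega_L\rangle$, $v_L=\langle\Omega_R|v|\Omega_R\rangle$ and $\bar v=\langle\Phi|v|\Phi\rangle$. Define

$$
b^-=u^*(K_>+v_R)u-K_>,\qquad b^+=u^*(K_<+v_L)u-K_<-k_0-\bar v .
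$$

Both have exponential tails. Their sum is $b=u^*(v_L+v_R-\bar v-v)u$, and the preceding identity says

$$
b\,\Omega=0 .\tag{13}
$$

*Step 4: a positive block Hamiltonian.* Let $I=[1,\ell]$. In this step subscripts denote translates, and $u,v,b^\pm,b$ are truncated to radius $\ell/10$, with $u$ kept unitary. This costs errors $\epsilon_\ell$.

Put $U_I=u_0u_\ell$. The vector $U_I\Omega$ is nearly fixed by $P_L$ and by the translate of $P_R$. It is therefore within $\epsilon_\ell$ of $\Omega_L\otimes\chi\otimes\Omega_{R,\ell}$ for some unit vector $\chi$ on $I$. Define $Q=U_I^*(1-|\chi\rangle\langle\chi|)U_I$. Then $\omega(Q)\le\epsilon_\ell$. For $B$ supported in $I$ away from $u_0$ and $u_\ell$,

$$
\|B(1-Q)\|\le\|B\Omega\|+\epsilon_\ell\|B\| .\tag{14}
$$

Let $h_I=\sum_{x=1}^{\ell-1}k_x+v_{R,0}+v_{L,\ell}$. Apply (10) to $X=U_I^*|\varphi\rangle\langle\chi|U_I$, where $\varphi\perp\chi$ is a unit vector on $I$. We obtain

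$$
|\langle\chi|h_I|\varphi\rangle|\le\epsilon_\ell,\qquad \langle\varphi|h_I|\varphi\rangle-\langle\chi|h_I|\chi\rangle\ge\gamma-\epsilon_\ell .
$$

Subtract a constant from $h_I$, correct it by $O(\epsilon_\ell)$, and conjugate by $U_I^*$. This gives an operator

$$
G=QGQ\ge\gamma Q,\qquad G=\sum_{x=1}^{\ell}k_x+b_0^-+b_\ell^++c_\ell+O(\epsilon_\ell).\tag{15}
$$

The constants $c_\ell$ are bounded, since $\omega(G)\le\epsilon_\ell$ and $\omega(k_x)=0$.

Let $\bar b$ be the average of $b_y$ over the middle third of $I$. The central claim is that, for all large $\ell$,

$$
Q\bar bQ\le G/2 .\tag{16}
$$

Suppose not. Then for arbitrarily large $\ell$ there are unit vectors in the range of $Q$ with $\langle\bar b\rangle>\langle G\rangle/2\ge\gamma/2$. Since $\|\bar b\|\le C$, Eq. (15) gives $\sum_{x=1}^\ell\langle k_x\rangle\le C$.

Every open segment has energy at least $-\|k_0\|$, since otherwise repeating it would give a negative energy density. The middle third therefore also has energy at most $C$. Average the states over translations within that third, and take a limit point. It is translation invariant with zero energy density, so by (H2) it equals $\omega$. Then $\omega(b)\ge\gamma/2$, which contradicts (13). This proves (16).

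Set $A=Q(G-\bar b)Q$, so that $\frac\gamma2Q\le A\le C\ell Q$. By (13) and (14), $A=G-\bar b+O(\epsilon_\ell)$. When the translates $A_x$ are summed around any long ring, the boundary terms cancel:

$$
K=\frac1\ell\sum_xA_x+\text{const}+\big(\text{$n$ terms of range $2\ell$ and norm $\epsilon_\ell$}\big).\tag{17}
$$

*Step 5: the counter.* Take $\ell=10m$ and divide the ring into blocks with lengths in $[m,2m)$. Let $Y$ now be the product of copies of $u$ at all block boundaries, truncated to radius $m/10$. As in Step 4, each block has a vector $\chi_j$ such that $q_j=Y^*(1-|\chi_j\rangle\langle\chi_j|)Y$ obeys $\omega(q_j)\le\epsilon_m$. The sum $N=\sum_jq_j$ is a counter with $P$ of rank one.

Let $j(x)$ be the block containing the centre of $I+x$. Equation (14) gives $q_{j(x)}\le Q_x+\epsilon_m$.

Let $P^{(x)}$ be the product of $1-q_j$ over the blocks within distance $2\ell$ of $x$. Their number is bounded, and they contain the support of $YA_xY^*$. After the circuit, $\omega$ restricted to these blocks is within $\epsilon_m$ of the pure state $\bigotimes_j\chi_j$. Hence $\|A_xP^{(x)}\|^2\le\omega(A_x^2)+\epsilon_m\le\epsilon_m$.

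For a suitable $\varepsilon=\epsilon_m$, the operator $A_x'=(1-P^{(x)})(A_x+\varepsilon)(1-P^{(x)})$ therefore satisfies

$$
\|A'_x-A_x\|\le\epsilon_m,\qquad A_x'P=0,\qquad A_x'\ge\tfrac\gamma2q_{j(x)} .
$$

Each block occurs as $j(x)$ at least $m$ times. Regard the blocks as sites and divide (17) by $m$. Up to a constant, $K/m=A'+V$. Here $A'$ has bounded range and strength, $A'P=0$, $A'\ge\gamma N/(20m)$, and $V$ has strength $\epsilon_m$.

The threshold in Lemma 2 is polynomial in $1/m$, so the lemma applies for one sufficiently large $m$. Fixing this $m$ gives (7) and proves Theorem 2. ∎

***String order of the Heisenberg chain*** – A nontrivial index guarantees string order for some choice of end operators. We need it for the particular operator $O_{jk}$.

**Lemma 3.** The ground state $\omega$ of $K_0$ satisfies $\omega(O_{0r})\ge c>0$ for all large $r$.

*Proof.* Let $R_x,R_z$ be the global $\pi$ rotations, normalized to fix $\Omega$. Let $\Sigma$ implement $R_z$ on the right half-chain. It commutes with $R_z$. The index of $\omega$ is $-1$ [6,7], which means that $\Sigma$ anticommutes with $R_x$.

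By irreducibility there is a local $X$ with $\|X\Sigma\Omega-\Omega\|\le\frac13$. Averaging $X\Sigma$ over the rotations, we may assume that $X$ transforms like $T^z$ under $R_x$ and $R_z$. Then

$$
O'=(X_r\Sigma_r)^*X_0\Sigma_0\qquad\text{satisfies}\qquad|\omega(O')|\ge\tfrac29 .
$$

The operator $O'$ is a string of $z$ rotations with two end operators that transform like $T^z$. These act on intervals $I\ni0$ and $I'\ni r$ of fixed length, which we take to be at least two.

We compare $O'$ with $O=O_{0r}$ on long even rings, using the sign structure found by Kennedy [22]. In the Cartesian basis $|x\rangle,|y\rangle,|z\rangle$, the operator $-\mathbf T\cdot\mathbf T'$ maps $|ab\rangle$ to $-|ba\rangle$ for $a\ne b$, and $|aa\rangle$ to $\sum_{b\ne a}|bb\rangle$.

Read the letters as quaternion units. The singlet ground state $\psi$ is supported on words with product $\pm1$. Multiply each such basis vector by that sign. Every bond term of $-K_0$ then has nonnegative entries, so we may take $\psi\ge0$.

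The operator $O$ also has nonnegative entries. It vanishes unless both end letters $a,b$ lie in $\{x,y\}$. In that case it maps $a\,w\,b$ to $(az)(z^{-1}wz)(z^{-1}b)$, which preserves the product.

Call two words on an interval equivalent if their products agree up to sign. The moves above connect equivalent words, since such words have the same letter counts modulo two. Let $Y$ have entry 1 between configurations that are equivalent on $I$ and on $I'$ and equal elsewhere, and entry 0 otherwise. Both $O$ and $O'$ multiply these two classes by $z$ and change no outside letter. Each class contains a word with $x$ or $y$ at a prescribed site. Hence $|O'|\le C\,YOY$ entrywise.

Let $K_{\rm out}$ consist of the bonds not meeting $I\cup I'$. Put $\psi_t=e^{-t(K_{\rm out}-E)}\psi\ge0$, where $E$ is the ground energy. Since $\|K_0-K_{\rm out}\|\le C$, we have $\|\psi_t-\psi\|\le Ct$ for $0<t\le1$. Dropping the four bonds at the edges of $I$ and $I'$ from $\psi=e^{-t(K_0-E)}\psi$ gives $\psi\ge c_tY\psi_t$ entrywise. The constant $c_t>0$ is independent of $r$ and $n$. Therefore

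$$
\langle\psi|O|\psi\rangle\ge c_t^2\langle\psi_t|YOY|\psi_t\rangle\ge c\,c_t^2\big(|\langle\psi|O'|\psi\rangle|-Ct\big).
$$

Let $n\to\infty$ and fix $t$ small. ∎

At $\beta=1/3$ the string order is $4/9$ [10]. By the preceding section and (9), we can choose $\delta$ so that $K_\beta$ is rigid and has string order bounded below by a positive constant in both windows of Theorem 1.

***Return to the spin-orbital model*** – For an interval $\Lambda$ of cells, let $p_\Lambda$ project on all of them being $\to\leftarrow$ triplets. Write a spin-1 interaction as a sum of terms $\Phi_\Lambda$ supported on intervals. Its *lift* $\Phi^\sharp$ is $\sum_\Lambda\Phi_\Lambda p_\Lambda$ on the cells $(2j,2j+1)$, plus the $\Theta$-translate of this sum. Lifts commute with every $\sigma_i^z$ and $d_i$. A flow is lifted by lifting its generator.

*Step 1: normal form.* We use a local Schrieffer-Wolff expansion [23]. For every order $m$ there is an anti-Hermitian $S=\sum_{j=1}^m\lambda^jS_j$ of finite range such that

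$$
e^SHe^{-S}=H'+V,\qquad H'=H_0+Z+\lambda^2\widetilde K^\sharp .\tag{18}
$$

All terms are SU(2) invariant and $\Theta$-covariant, and:

- $Z$ has finite range and $\pm Z\le C|\lambda|N_0$.
- $\widetilde K$ is a translation-invariant finite-range spin-1 Hamiltonian. Up to a constant it is $JK_\beta$ plus an interaction of strength $O(\lambda)$.
- $V$ has class 1 and strength $O(\lambda^{m+1})$.

To construct $S_j$, write the coefficient of $\lambda^j$ as $[S_j,H_0]$ plus the translates of a known local term $X$. Choose an interval $\Lambda$ of cells containing the support of $X$ and one spare cell at each end. Put

$$
t=H_{0,\Lambda}^{-1}(1-p_\Lambda)Xp_\Lambda ,
$$

where $H_{0,\Lambda}$ contains the bond terms of $H_0$, in the form (2), inside $\Lambda$. The end cells keep their orbitals. Completing $\Lambda$ to a ring by triplet cells and using Lemma 1 shows that the inverse exists on this range.

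On the matching half of $\ker H_0$ we have $X+[t-t^*,H_0]=p_\Lambda Xp_\Lambda$. Both $t$ and $t^*$ annihilate the other half. Repeat the construction for the other cell pattern, and let $S_j$ be the sum of all translates of the two operators $t-t^*$.

The terms $p_\Lambda Xp_\Lambda$ sum to a lift. They vanish at first order and give (4) at second order. Each remaining local term is Hermitian and annihilates $\ker H_0$. It therefore annihilates every state with no defect near its support, and is bounded by a multiple of the sum of nearby $d_i$. These terms form $Z$. The remainder of the convergent commutator series is $V$.

*Step 2: a linear bound for $H'$.* For small $\lambda$, $\widetilde K$ is rigid. Let $U$, $N$ and $\kappa_0$ be as in (7); their bounds are independent of $\lambda$. The ground state $\tilde\psi$ is unique, hence translation invariant. Let $e$ be its energy per cell.

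For any proper interval $\Lambda$ we have

$$
U_\Lambda^*\widetilde K_\Lambda U_\Lambda-e|\Lambda|\ge\kappa_0N_\Lambda-C,\tag{19}
$$

where the subscript keeps only the terms, or generator terms, inside $\Lambda$. To see this, evaluate $\widetilde K-en\ge\kappa_0UNU^*$ in the product of an arbitrary state on $\Lambda$ and the restriction of $\tilde\psi$ to the complement. The left side becomes $\widetilde K_\Lambda-e|\Lambda|+O(1)$. On the right, use $N\ge N_\Lambda$. Replacing $U$ by $U_\Lambda$ then costs $O(1)$ in total, by the Lieb-Robinson bound.

Now fix the values of all $\sigma_i^z$ and $d_i$. Lifts act separately on the maximal runs of triplet cells. A site outside these runs points along a defect bond. So if $N_0\ge1$, there are at most $2N_0$ such sites and at most $2N_0$ runs. Apply (19) to each run, or (7) if $N_0=0$. With Lemma 1 this gives, for small $\lambda$,

$$
A:=U^{\sharp*}(H'-\lambda^2en)U^\sharp\ \ge\ \tfrac12c_0N_0+\kappa_0\lambda^2N^\sharp\ \ge\ \kappa_0\lambda^2(N_0+N^\sharp).\tag{20}
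$$

*Step 3: the remainder.* The projectors in $N_0+N^\sharp$ commute, and we merge those attached to the same site. Their common kernel is spanned by $\Omega^\pm=U^{\sharp*}\tilde\psi^\pm$, and $A\Omega^\pm=0$.

A ball without defects has one of two orbital patterns. These are distinguished by a site outside the support of $B$, and for each pattern (6) is inherited from $N$. We thus have a counter. It satisfies case 2 of Lemma 2 with the unitary $U^{\sharp*}\Theta U^\sharp$.

The interactions $A$ and $U^{\sharp*}VU^\sharp$ have strengths $O(1)$ and $O(\lambda^{m+1})$ in some class $\theta$. This class does not depend on $m$, because the finite-range correction to $JK_\beta$ belongs to every class. Choose $m\ge2p+1$. Lemma 2 then applies with $\kappa=\kappa_0\lambda^2$ and $\rho=O(\lambda)$.

By (20), the spectrum of $A$ below $c_0/2$ consists of two copies of that of $\lambda^2(\widetilde K-en)$. The gap of $\widetilde K$ is $J\gamma_n(\beta)[1+O(|\lambda|^{1/2})]$. It is bounded above, as a single-site trial excitation shows. Equation (8) now gives part (a).

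For (b), compose three flows:

1. the lifted spectral flow from $JK_\beta$ to $\widetilde K$;
2. the spectral flow from $H'$ to $H'+V$;
3. $e^{-S}$.

Each has SU(2)-invariant terms. Each changes $O_{jk}$ and $\sigma_i^z$ by $O(\lambda)$, by (9) for the first two and by the same argument for the third. This proves (b) and (c). The string order then follows from that of $\psi_\beta$, and Theorem 1 is proved. ∎

***In conclusion***, arbitrarily weak orbital mixing turns the extensively degenerate paramagnet into a gapped, string-ordered Haldane state, both at weak Hund coupling and around the AKLT line (5). Along the way we have shown that (H1) and (H2) suffice for gap stability in one dimension, without frustration-freeness or reflection positivity.

The constants $\delta$ and $\lambda_0$ are not explicit, and we have not treated the edge spectrum of open chains. Elsewhere in the region (3) the result is conditional: the same proof gives (a)–(c) at and near any $\beta$ for which $K_\beta$ satisfies (H1) and (H2). Equation (4) confines $\beta$ to $(0,1)$, inside the numerically established Haldane range [24], so we expect these conclusions throughout the paramagnetic region.

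---

[1] M. Greiner et al., Nature **415**, 39 (2002).

[2] P. Sompet et al., Nature **606**, 484 (2022).

[3] G. Sun and T. Vekua, arXiv:1401.6401.

[4] F. D. M. Haldane, Phys. Rev. Lett. **50**, 1153 (1983).

[5] OpenAI, *The periodic spin-one Haldane gap*, preprint (September 24, 2026), github.com/openai/math.

[6] H. Tasaki, arXiv:2610.34330.

[7] H. Tasaki, arXiv:2609.34119, building on OpenAI, *A boundary-field gap for the spin-one Heisenberg chain*, preprint (2026). The state considered there equals $\omega$ by Theorem 2.3 of Ref. [6].

[8] S. Lu, arXiv:2611.11049; D. Richards-Smith, arXiv:2611.39275.

[9] I. Affleck, T. Kennedy, E. H. Lieb, and H. Tasaki, Commun. Math. Phys. **115**, 477 (1988); S. Knabe, J. Stat. Phys. **52**, 627 (1988).

[10] M. den Nijs and K. Rommelse, Phys. Rev. B **40**, 4709 (1989); T. Kennedy and H. Tasaki, Commun. Math. Phys. **147**, 431 (1992).

[11] O. Bratteli, A. Kishimoto, and D. W. Robinson, Commun. Math. Phys. **64**, 41 (1978).

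[12] J. Villain, R. Bidaux, J.-P. Carton, and R. Conte, J. Physique **41**, 1263 (1980); C. L. Henley, Phys. Rev. Lett. **62**, 2056 (1989).

[13] H. Yang, H. Nakano, and H. Katsura, arXiv:2003.01705.

[14] D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006).

[15] S. Bravyi and M. B. Hastings, Commun. Math. Phys. **307**, 609 (2011); S. Michalakis and J. P. Zwolak, ibid. **322**, 277 (2013); B. Nachtergaele, R. Sims, and A. Young, Ann. Henri Poincaré **23**, 393 (2022).

[16] A. Kitaev, Ann. Phys. **321**, 2 (2006); M. B. Hastings, Phys. Rev. B **73**, 085115 (2006).

[17] S. Bachmann, S. Michalakis, B. Nachtergaele, and R. Sims, Commun. Math. Phys. **309**, 835 (2012); B. Nachtergaele, R. Sims, and A. Young, J. Math. Phys. **60**, 061101 (2019).

[18] T. Matsui, Rev. Math. Phys. **25**, 1350017 (2013); see also Sec. 2 of arXiv:2609.34119.

[19] B. Nachtergaele and R. Sims, *Locality estimates for quantum spin systems*, arXiv:0712.3318.

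[20] Y. Huang, arXiv:1403.0327.

[21] A. Kapustin, N. Sopenko, and B. Yang, J. Math. Phys. **62**, 081901 (2021); see also arXiv:2612.49059 and references therein.

[22] T. Kennedy, J. Phys.: Condens. Matter **6**, 8015 (1994).

[23] N. Datta, R. Fernández, J. Fröhlich, and L. Rey-Bellet, Helv. Phys. Acta **69**, 752 (1996); S. Bravyi, D. P. DiVincenzo, and D. Loss, Ann. Phys. **326**, 2793 (2011).

[24] A. Läuchli, G. Schmid, and S. Trebst, Phys. Rev. B **74**, 144426 (2006).
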